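\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathcal P}
\newcommand{\inv}{^{-1}}

\title{Combing groups with linear filling length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gilman, Holt and Rees found real-time combings for several families of nilpotent groups, embedded every polycyclic-by-finite group in a real-time combable group, and asked whether all finitely generated nilpotent groups are real-time combable.

It is shown here that a finitely generated group has an asynchronous combing if and only if it is finitely presented with linear filling length, and that it then has a boundedly asynchronous real-time combing. Every polycyclic-by-finite group is shown to satisfy these conditions. For nilpotent-by-finite groups the combing can be chosen with polynomially bounded length function, and for groups of class 2 with quadratic length function.
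\end{abstract}
AMS subject classifications: 20F65, 20F10, secondary: 20F18, 68Q45

\section{Introduction}

This article determines which finitely generated groups are asynchronously combable, and uses the answer to construct real-time combings for all nilpotent and polycyclic groups.

A combing selects paths from the identity to the elements of a group, in such a way that paths to neighbouring elements can be traversed close together. Regular languages of such paths give the automatic and asynchronously automatic groups, among which the only nilpotent groups are the virtually abelian ones \cite{ECHLPT}. Gilman, Holt and Rees \cite{GHR} asked whether real-time languages suffice for all finitely generated nilpotent groups. Using Bridson's combings of split extensions \cite{Bridson}, they proved this for class 2 groups with cyclic commutator subgroup or at most three generators, and for some other families. They also embedded every polycyclic-by-finite group in a real-time combable group, and exhibited a class 2 group which does not split as their method requires.

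Dilations give asynchronous combings of homogeneous nilpotent groups \cite{Gromov,Pittet}, but not every nilpotent group is homogeneous. Gersten \cite{Gersten} showed that linear filling length is necessary for combability, and nilpotent groups do have linear filling length \cite{Riley,GHRi}. Riley \cite[Section 4.2]{Riley2} asks whether the same is true of polycyclic groups, and whether every nilpotent group of class $c$ has a combing with length function $O(n^c)$.

We prove the converse of Gersten's result: a group with linear filling length has a combing, which can be taken to be bijective, boundedly asynchronous and real-time (Theorem~\ref{main}). We then show that polycyclic-by-finite groups have linear filling length (Theorem~\ref{polycyclic}). This answers the question of \cite{GHR} and the first of Riley's questions, and removes the need for an embedding. A second construction gives every nilpotent-by-finite group such a combing with polynomially bounded length function (Theorem~\ref{nilpotent}). We obtain the degree $c$ only for positively graded groups, and hence for all groups of class 2 (Proposition~\ref{graded}). We do not settle Riley's second question in general.

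The following example lies behind both constructions. On a sphere of large radius, draw a spiral from pole to pole with successive turns one unit apart, and reach each point by following the spiral from the north pole. Paths to neighbouring points on successive turns fellow-travel, because one traveller can gain a turn near the pole and keep that lead. So the sphere is combed with a constant independent of its radius.

In particular, asynchronous combings cannot in general be used to fill 2-spheres. Indeed we find that Stallings' group, which is not of type $FP_3$, is combable. This is consistent with Gersten's theorem \cite{Gersten} that a group having a combing \emph{with a departure function} is of type $FP_3$; we claim no departure function for our combings. Theorem 1 of \cite{JOR} asserts type $F_\infty$ for groups with an asynchronous combing as defined in that paper. Corollary~\ref{quadratic} shows that this assertion is false for the definition in \cite{GHR}, which is the one used here.

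Several of our tools are borrowed. The ordered set in Section~\ref{spiral} is a combinatorial form of a ping-pong action of a free group on the circle, lifted to the line, as used to construct left orders in \cite{Sunic}; see also \cite{ARS}. The averaging in Proposition~\ref{padding} is the device by which Deroin, Kleptsyn and Navas \cite{DKN} make group actions bi-Lipschitz. Section~\ref{poly} combines a form of the Eilenberg swindle with the cubes of paths of Adams \cite{Adams}, and with covers at all scales as used for Lipschitz extension in \cite{LS}.

\section{Definitions and notations}

Let $G$ be a group with a finite inverse closed generating set $X$, where $1\notin X$. Our results are trivial for finite groups, so we assume that $G$ is infinite. We write $d$ for the word metric, $|g|=d(1,g)$, and $l(w)$ for the length of a word $w$. A word is also regarded as a unit speed path $w(t)$ from $1$ in the Cayley graph, stationary for $t\ge l(w)$. Elements are represented, and ordered, by their ShortLex least words. For $a\le b$ let $[a,b]$ be the ShortLex least geodesic from $a$ to $b$, and let $[b,a]$ be its reverse.

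As in \cite{GHR}, words $v,w$ \emph{asynchronously $K$-fellow-travel} if $d(v(t),w(h(t)))\le K$ for all $t$, for some differentiable increasing bijection $h:[0,l(v)+1]\to[0,l(w)+1]$. A set of words mapping onto $G$ is a \emph{combing} if this holds, with a fixed $K$, for all pairs of its words which represent equal or adjacent elements. It is \emph{boundedly asynchronous} if we can also take $1/M\le h'\le M$ for a fixed $M$, and \emph{bijective} if it has one word for each element. Its \emph{length function} assigns to $n$ the greatest length of one of its words representing an element $g$ with $|g|\le n$. It is \emph{real-time} if it is accepted by a deterministic multitape Turing machine which reads one input symbol at each move and halts at the end of the input.

We say that $G$ has \emph{linear filling length} if it is finitely presented, and each word of length $n$ representing $1$ can be reduced to the empty word by free insertions, free reductions and applications of relators, through words of length $O(n)$. This does not depend on the presentation \cite{GR}.

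A \emph{$K$-walk} is a map $f$ from an interval of $\Z$ to $G$ with $d(f(s),f(s+1))\le K$ for all $s$. A \emph{path} is a finite 1-walk. We turn finite walks into paths by inserting the chosen geodesics. For finite walks $\alpha,\beta$, the \emph{Fr\'echet distance} $\rho(\alpha,\beta)$ is the least $K$ such that, after some terms have been repeated, the two walks have equally many terms and corresponding terms are within distance $K$. This is a pseudometric, and concatenation satisfies
\begin{equation}\label{max}
\rho(\alpha\beta,\alpha'\beta')\le\max\{\rho(\alpha,\alpha'),\rho(\beta,\beta')\}.
\end{equation}
Paths $\gamma_g$ from $1$ to $g$ form a combing precisely when $\rho(\gamma_g,\gamma_{gx})$ is bounded for $g\in G$, $x\in X$.

A \emph{$K$-deformation} is a finite sequence $F_0,F_1,\ldots$ of $K$-walks on one interval, with $d(F_h(s),F_{h+1}(s))\le K$ for all $h,s$. The following property makes sense in any metric space.
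\begin{description}
\item[(D)] For each $K$ there is a $K'$ such that any two $K$-walks on the same finite interval, with the same first terms and the same last terms, are joined by a $K'$-deformation which fixes those terms.
\end{description}
It is invariant under quasi-isometry: push the two walks forward, deform, pull back, and restore the end terms.

\begin{lemma}\label{fl}
{\rm (a) (Gersten \cite{Gersten})} If $G$ has a combing, then it has linear filling length.

{\rm (b)} If $G$ has linear filling length, then it has property {\rm (D)}.
\end{lemma}
\begin{proof}
(a) Choose one combing path $\gamma_g$ for each $g$, and let $h_0,\ldots,h_n$ be a closed path at $1$. By repeating terms we can index all the $\gamma_{h_i}$ by one interval, so that $\gamma_{h_i}$ and $\gamma_{h_{i+1}}$ are pointwise boundedly close for $0\le i<n$. At each time we then have a walk with $n$ bounded steps whose ends lie on the fixed path $\gamma_1$. It closes up to a loop at $1$ of length $O(n)$. Successive loops differ by a ladder of cells of bounded perimeter, which can be crossed one at a time.

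(b) Let $f,f'$ be $K$-walks on $[0,n]$ with the same ends, and assume $f(0)=1$. They give words $u,u'$ of length at most $Kn$. By way of $uu'^{-1}u'$ we can transform $u$ into $u'$ through words of length at most $An$, for an integer $A\ge K$ depending only on $K$. Associate to each of these words $v$ the $A$-walk $s\mapsto v(As)$. Each move replaces a subword of bounded length by another representing the same element, so it changes every $v(As)$ by a bounded distance. Finally, if $f(s)$ occurs at position $a_s$ of $u$, then the walks $s\mapsto u(\min(a_s+h,As))$, $0\le h\le An$, join $f$ to the walk associated to $u$. The same applies to $f'$.
\end{proof}

\begin{lemma}\label{standard}
Suppose that $G$ has property {\rm (D)}. Then its word problem is soluble in exponential time. Further, for each $K\ge1$ there is a $K'\ge K$ and a rule which assigns to any $K$-walks $f,f'$ on $[0,n]$ with $f(0)=f'(0)$ a $K'$-deformation from $f$ to $f'$, in which the first term is fixed and the last term runs along $[f(n),f'(n)]$, possibly with repetitions. The deformation has $2^{O(n)}$ members, has only one if $f=f'$, and can be computed in time $2^{O(n+|f(0)|)}$.
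\end{lemma}
\begin{proof}
Let $u$ be $f$ followed by $[f(n),f'(n)]$, a geodesic of length $e\le2Kn$. Use the walks $s\mapsto u(\min(s+h,(2K+1)s))$, $0\le h\le e$, to move the last term, and then apply (D). This proves existence.

There are $2^{O(n)}$ $K'$-walks on $[0,n]$ with a given first term. If they are recorded by their increments, a finite multiplication table suffices to decide whether two of them are pointwise $K'$-close, and to find the difference of their last terms. So breadth-first search finds a shortest deformation within the stated bounds, and we take the first one found. The same search solves the word problem, since a word represents $1$ exactly when its path can be deformed to a constant with its ends fixed.
\end{proof}

We call this the \emph{standard deformation}, and transfer it to other intervals by translation. The next result allows us to forget about real-time machines and bounds on asynchronicity for most of the article.

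\begin{proposition}\label{padding}
Let $\{\gamma_g\}$ be a bijective combing of $G$. Suppose that $\gamma_g$ and the ShortLex word for $g$ can be computed from any word for $g$ in exponential (respectively polynomial) time. Then $G$ has a bijective, boundedly asynchronous, real-time combing over $X$, with exponentially (respectively polynomially) bounded length function.
\end{proposition}
\begin{proof}
Fix distinct $a,b\in X$. We may assume that $l_g=l(\gamma_g)\ge1$. We have $l_g\le T(|g|)$, where $T(n)$ is $C^{n+1}$ or $C(n+1)^C$. In either case $T(n+k)\le B^kT(n)$ for some integer $B$.

For adjacent $g,gx$, dynamic programming finds a sequence of pairs of positions $(i_s,j_s)$, $0\le s\le S$, which witnesses the bound on $\rho(\gamma_g,\gamma_{gx})$. Let $h_{g,x}$ be the piecewise linear homeomorphism of $[0,1]$ taking $(i_s+s/S)/(l_g+1)$ to $(j_s+s/S)/(l_{gx}+1)$. We do this when $g<gx$, and put $h_{gx,x\inv}=h_{g,x}\inv$. For a word $w$, let $h_{g,w}$ be the composite of these maps along the path from $g$ labelled $w$. With $\epsilon=1/(2B|X|)$, define
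\[
m_g(t)=\sum_{w\in X^*}\epsilon^{l(w)}l_{gw}h_{g,w}(t)
      =l_gt+\epsilon\sum_{x\in X}m_{gx}(h_{g,x}(t)).
\]
The words of length $k$ contribute at most $2^{-k}T(|g|)$. By the second expression, applied to $g$ and to $gx$, the increments of $m_g$ and $m_{gx}\circ h_{g,x}$ on any interval agree within a factor $1/\epsilon$. Put $\mu_g(t)=l_gt+2m_g(t)$. Then $\mu_{gx}\circ h_{g,x}\circ\mu_g\inv$ is $(2/\epsilon)$-bi-Lipschitz.

Let $\tilde m_g$ be the sum over $l(w)\le\lceil\log_2T(|g|)\rceil$. It differs from $m_g$ by at most $1$, and has $T(|g|)^{O(1)}$ terms. Form $u_g$ by inserting copies of $aa\inv$ before the letters of $\gamma_g$, so that the $i$-th letter moves to position $i+2\lfloor\tilde m_g(i/l_g)\rfloor$. This position is within $4$ of $\mu_g(i/l_g)$, so $u_g(\mu_g(t))$ is boundedly close to $\gamma_g(l_gt)$. Hence $u_g$ and $u_{gx}$ fellow-travel by way of the bi-Lipschitz map above. Also $u_g$ is computable in exponential, respectively polynomial, time.

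If $x_1\cdots x_n$ is the ShortLex word for $g$, our word for $g$ is
\[
(aa\inv x_1x_1\inv)\cdots(aa\inv x_nx_n\inv)\,bb\inv\,(aa\inv)^{R(n)}\,u_g .
\]
Here $R(n)$ is the running time on unary input $n$ of a fixed counting machine, chosen so that $R(n)$ is comparable to $E^n$, respectively $(n+1)^E$, for some $E$, and exceeds the time needed for the following computation. A real-time machine decodes $x_1\cdots x_n$ and starts the counting machine. While reading $(aa\inv)^{R(n)}$ it checks that the decoded word is ShortLex least, writes $u_g$ on a tape and rewinds that tape. It then compares $u_g$ with the remaining input.

For adjacent elements, the parts preceding $u_g$ have comparable lengths and stay within distance $1$ of the identity, so they can be matched linearly. Rescaling the domain and range of the resulting bi-Lipschitz map, which moves points a bounded distance, and then smoothing it, gives the required function $h$.
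\end{proof}

\section{A spiral combing}\label{spiral}

This section is occupied by the proof of the following result.

\begin{theorem}\label{main}
The following are equivalent for a finitely generated group $G$.
\begin{description}
\item[(a)] $G$ has an asynchronous combing.
\item[(b)] $G$ has linear filling length.
\item[(c)] $G$ has property {\rm (D)}.
\item[(d)] $G$ has a bijective, boundedly asynchronous, real-time combing over each finite generating set.
\end{description}
\end{theorem}

By Lemma~\ref{fl} and Proposition~\ref{padding}, it is enough to assume (D) and construct a combing which is computable in exponential time. We first contract all infinite walks to the identity by local rules. We then arrange the reduced paths leaving $g$, together with the stages of this contraction, in a linear order which is preserved when $g$ is replaced by a neighbour.

\subsection{Contracting walks by local rules}

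Put $m=|X|$. Given an integer $Q\ge2$, let $\ell(t)$ be the least positive integer with $t<Q^{\ell(t)}$.

\begin{proposition}\label{local}
There are constants $K$ and $Q\ge2000m$, and operators $P_t$ $(t\in\Z)$ taking $1$-walks $p:\Z\to G$ to $K$-walks $P_tp:\Z\to G$, with the following properties.
\begin{description}
\item[(a)] $P_tp=p$ for $t\le0$, and $d(P_tp(s),P_{t+1}p(s))\le K$ for all $t,s$.
\item[(b)] $P_tp(s)$ is a function of $t$ and the sequence $p(s-9\ell(t)),\ldots,p(s+9\ell(t))$ alone. For $t>0$ it is computable in time $2^{O(\ell(t)+|p(s)|)}$.
\item[(c)] $P_tp(s)=1$ whenever $|p(s)|<900\ell(t)-1000$.
\end{description}
\end{proposition}
\begin{proof}
List $G$ in ShortLex order as $g_0,g_1,\ldots$. Put $A=1000$ and $L_j=1+\lfloor|g_j|/A\rfloor$, and let
\[ M_j=\{s: p(s)\notin\{g_0,\ldots,g_{j-1}\}\}. \]
We define a walk $q_j$. Set $q_j(s)=p(s)$ if $s\in M_j$, and $q_j(s)=1$ if $s$ has distance at least $L_j$ from $M_j$. Call integers of these two kinds \emph{pinned}. Any $2L_j-1$ consecutive integers include a pinned one.

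If $a<b$ are successive pinned integers, then $d(q_j(a),q_j(b))\le A(b-a)$. This is clear if both or neither lie in $M_j$. If, say, only $a$ does, then $b-a\ge L_j$, and $a+1\notin M_j$ gives $|p(a)|\le|g_j|+1\le AL_j$. Between $a$ and $b$, let $q_j$ follow $[q_j(a),q_j(b)]$ at speed $A$, and wait when it arrives. Then $q_j$ is an $A$-walk, $q_0=p$, and $q_j(s)$ is determined by the terms of $p$ within $3L_j$ of $s$.

We pass from $q_j$ to $q_{j+1}$ in two phases. Write $L=L_{j+1}$, $n=|g_j|$ and $\sigma=[1,g_j]$, and let $\delta(s)\le\infty$ be the distance from $s$ to $M_{j+1}$. If $\delta(s)\ge2L$, then the nearest pinned integers on each side of $s$ lie outside $M_{j+1}$, so $q_j$ takes the value $1$ or $g_j$ at them. Hence $q_j(s)$ lies on $\sigma$. For $h=n,n-1,\ldots,0$ put $c_h(s)=\max\{h,\,n-A(\delta(s)-2L)\}$ and
\[
q^h(s)=\begin{cases}q_j(s)&\text{if }\delta(s)\le2L,\\
\sigma(\min\{|q_j(s)|,c_h(s)\})&\text{if }\delta(s)\ge2L.\end{cases}
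\]
The formulas agree when $\delta(s)=2L$, and any two adjacent integers fall under a common case. So the $q^h$ form an $A$-deformation starting at $q^n=q_j$. This is the first phase.

Since $AL\ge n$, both $q^0$ and $q_{j+1}$ equal $1$ where $\delta\ge3L$. Both equal $p$ where $\delta=0$. The integers of these two kinds cut $\Z$ into intervals of length less than $6L$. In the second phase we run the standard deformations from $q^0$ to $q_{j+1}$ on all these intervals simultaneously, prolonging them by repetition to a common length $2^{O(L)}$ which depends only on $L$. In both phases the value at $s$ is determined by the terms of $p$ within $9L$ of $s$.

For each $L\ge1$ there are between $1$ and $2^{O(L)}$ indices $j$ with $L_{j+1}=L$, and their phases contain $2^{O(L)}$ walks in all. If $Q$ is large, we can list these walks in order as $P_tp$, $Q^{L-1}\le t<Q^L$, repeating the last as necessary. This gives (a) and (b). For (c), note that $|g_j|\ge1000L-1001$. If $|p(s)|<900L-1000$, then no point of $M_j$ is within $9L$ of $s$, and the value at $s$ is $1$ throughout both phases.
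\end{proof}

\subsection{An ordered set of addresses}

Let $Fr$ be the free group on $y_1,\ldots,y_m$, mapped onto $G$ by sending these generators to the elements of $X$. Define $y_i$ for all $i\in\Z$ by $y_{i+m}=y_i\inv$. An \emph{address} is a sequence
\[
\xi=(t_0,\ldots,t_k),\qquad k\ge0,\quad t_0,\ldots,t_{k-1}\in\Z,\quad t_k\in\Z+\tfrac12,
\]
in which successive entries differ by less than $m$. No address is a proper prefix of another, and we order the addresses lexicographically.

The word $w(\xi)=y_{t_0}\cdots y_{t_{k-1}}$ is reduced. Conversely, a reduced word and a half-integer $t_k$ determine $t_{k-1},\ldots,t_0$ in turn. So $\xi\mapsto(w(\xi),t_k)$ identifies the set of addresses with $Fr\times(\Z+\frac12)$, and $Fr$ acts on it by left multiplication on the first factor.

\begin{lemma}\label{order}
This action preserves the order.
\end{lemma}
\begin{proof}
For each $b\equiv a\pmod{2m}$, the generator $y_a$ prefixes the entry $b$ to the addresses with $|t_0-b|<m$, and deletes the first entry from those with $t_0=b+m$. As $b$ varies, these sets partition the addresses into successive intervals. They are mapped, in order, onto the successive intervals defined by $t_0=b$ and by $b<t_0<b+2m$.
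\end{proof}

Call a pair of consecutive addresses a \emph{link}. Among the addresses which begin with a given integer sequence ending in $i$, the least continues with $i-m+\frac12$ and the greatest with $i+m-\frac12$. Hence the links are the pairs of addresses
\begin{equation}\label{link}
(t_0,\ldots,t_{k-1},\,i\pm\tfrac12),\qquad
(t_0,\ldots,t_{k-1},\,i,\,i\pm(m-\tfrac12)),
\end{equation}
with the same sign in both. We call $k$ the \emph{depth} of the link. By Lemma~\ref{order}, $Fr$ permutes the links. A generator either deletes the first entry from both members of a link, or prefixes an entry to both, or takes a link of depth $0$ to another of depth $0$.

\subsection{Construction of the combing}

Let $g\in G$ and $\xi=(t_0,\ldots,t_k)$. Define $p(s)=gy_{t_0}\cdots y_{t_{s-1}}$ for $0\le s\le k$, and extend $p$ to $\Z$ by making it constant beyond each end. For $s\ge0$ put
\[
t(s)=\lfloor t_{\min(s,k)}\rfloor,\qquad \ell_s=\ell(t(s)),\qquad f(s)=P_{t(s)}p(s).
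\]
Since $|t(s+1)-t(s)|\le m$, the map $f$ is an $(m+1)K$-walk. Its eventual value $z$ depends only on $gw(\xi)$ and $t_k$. We define
\[ D=200\ell_0,\qquad \Phi(g,\xi)=f(D). \]

As $Q\ge2000m$, the function $\ell$ changes by at most $1+\lfloor e/2000\rfloor$ on an interval of length $me$. In particular
\begin{equation}\label{slow}
|\ell_s-\ell_0|\le1+s/2000 .
\end{equation}
So $9\ell_D<19\ell_0$, and $\Phi(g,\xi)$ depends only on $g$ and the first $300\ell_0$ entries of $\xi$.

Now let $e=\{\xi<\xi'\}$ be a link, and let $k$ denote its depth. We use primes for the data belonging to $\xi'$. Let $\lambda$ be the eventual value of $\ell_s$ for $\xi$. By (\ref{link}), all the numbers $t(s),t'(s)$ with $s\ge k$ lie within $m$ of one another. Hence, for both members of the link,
\begin{equation}\label{slow2}
|\ell_s-\lambda|\le1+|k-s|/1000 .
\end{equation}
If $|k-s|\ge20\lambda$, this gives $9\ell_s\le|k-s|-1$. Now $p$ and $p'$ agree up to time $k$, and both are constant from time $k+1$. So Proposition~\ref{local}(b) shows that $f(s)=f'(s)$ for $0\le s\le k-20\lambda$, and that $f(s)=z$ and $f'(s)=z'$ for $s\ge k+20\lambda$.

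We define a walk $E(g,e)$ as follows. If $k<40\lambda$, it is $[z,z']$. If $k\ge40\lambda$, let $F_0,F_1,\ldots$ be the standard deformation from $f$ to $f'$ on the interval
\[ J=[k-20\lambda,k+20\lambda]. \]
It is a $K_1$-deformation for a constant $K_1\ge(m+1)K$. Extend each $F_h$ by $f$ to the left of $J$, and by a constant to the right. In this case $D=D'$, and we let $E(g,e)$ be the walk $F_0(D),F_1(D),\ldots$.

\begin{lemma}\label{connect}
$E(g,e)$ is a $K_1$-walk from $\Phi(g,\xi)$ to $\Phi(g,\xi')$. If $k\le40\lambda$ it is $[z,z']$, up to repetitions. If $k\ge300\ell_0$ it is constant.
\end{lemma}
\begin{proof}
By (\ref{slow2}), $\lambda\le2\ell_0+k/1000$ for both members of the link. If $k\le40\lambda$, then $D,D'\ge96\lambda>k+20\lambda$. This gives the first two assertions in that case; when $k>40\lambda$ the first is immediate. If $k\ge300\ell_0$, then $20\lambda<k/6$ and $D\le2k/3$. So $k>40\lambda$, and $D$ lies to the left of $J$.
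\end{proof}

\begin{lemma}\label{travel}
For each generator $y=y_i$ we have $\rho(E(g,e),E(gy,y\inv e))\le201K_1$.
\end{lemma}
\begin{proof}
The pairs $(g,e)$ and $(gy,y\inv e)$ have the same $\lambda$, $z$ and $z'$. So if both depths are at most $40\lambda$, the result follows from Lemma~\ref{connect}. Otherwise we may assume by symmetry that $y\inv$ deletes the first entry from both members of $e$, and that $k-1\ge40\lambda$.

Use bars for the data of $(gy,y\inv e)$. Then $\bar p(s)=p(s+1)$ and $\bar t(s)=t(s+1)$ for $s\ge0$. Hence $\bar f(s)=f(s+1)$ whenever $s\ge9\bar\ell_s$, and likewise for $f'$. This condition holds at $s=\bar D$ by (\ref{slow}). It holds on $\bar J=J-1$ by (\ref{slow2}), since there $s\ge20\lambda$ and $9\bar\ell_s<19\lambda$. Therefore the two standard deformations are translates of each other, and $\bar F_h(\bar D)=F_h(\bar D+1)$ for all $h$. Finally $|D-\bar D|\le200$, and each $F_h$ is a $K_1$-walk.
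\end{proof}

\begin{lemma}\label{ends}
{\rm (a)} On the addresses with $|t_0|\le2m$, and the links between them, all values of $\Phi(g,\cdot)$ and $E(g,\cdot)$ are within a uniformly bounded distance of $g$.

{\rm (b)} On the addresses with $\ell_0\ge|g|+6$, and the links between them, all these values are $1$.
\end{lemma}
\begin{proof}
(a) Here $\ell_0=1$ and $t(200)\le202m$, so $d(\Phi(g,\xi),g)\le200+202mK$. A non-constant $E(g,e)$ has $k<300$, and so $\lambda\le2$. It is either a geodesic between two such values of $\Phi$, or a $K_1$-walk with boundedly many terms.

(b) For $0\le s\le400\ell_0$, (\ref{slow}) gives
\[ 900\ell_s-1000\ge720\ell_0-1900>401\ell_0\ge|p(s)|, \]
so $f(s)=1$. Thus $\Phi=1$. By Lemma~\ref{connect} it remains to consider links with $40\lambda<k<300\ell_0$. For these $J\subseteq[0,346\ell_0]$, so $f=f'$ on $J$, and the standard deformation has one member.
\end{proof}

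For addresses $\xi<\eta$ we now define a walk $\gamma_g[\xi,\eta]$. Choose $N$ larger than the numbers of entries of $\xi$ and $\eta$, and at least $300\ell_0$ for every address from $\xi$ to $\eta$. List in order the finitely many addresses from $\xi$ to $\eta$ with at most $N+1$ entries. Two successive addresses in this list either form a link or share their first $N$ entries, and in the latter case $\Phi(g,\cdot)$ has the same value on both. So the walks $E(g,e)$ for the links in the list concatenate to give a $K_1$-walk $\gamma_g[\xi,\eta]$ from $\Phi(g,\xi)$ to $\Phi(g,\eta)$. By Lemma~\ref{connect}, increasing $N$ only repeats terms.

There are only finitely many links $e$ between $\xi$ and $\eta$ for which $E(g,e)$ or $E(gy,y\inv e)$ is non-constant. Applying Lemmas~\ref{order} and~\ref{travel} and inequality (\ref{max}) to a non-empty finite set of links containing these, we obtain
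\begin{equation}\label{ft}
\rho(\gamma_g[\xi,\eta],\ \gamma_{gy}[y\inv\xi,y\inv\eta])\le201K_1 .
\end{equation}

Take the one-entry addresses $\xi_0=(\frac12)$ and $\eta_g=(Q^{|g|+6}+\frac12)$, and put $\gamma_g=\gamma_g[\xi_0,\eta_g]$. By Lemma~\ref{ends}, this walk starts boundedly close to $g$ and ends at $1$. By the same lemma, increasing $\eta_g$ only repeats terms, and replacing $\xi_0$ by $y\inv\xi_0$ only adds or removes an initial segment of bounded diameter. So (\ref{ft}), with $\xi=\xi_0$ and $\eta$ large, bounds $\rho(\gamma_g,\gamma_{gy})$ independently of $g$. Reversing $\gamma_g$, appending $g$ and inserting geodesics gives a combing.

We may take $N=O(|g|+1)$, so the list has $2^{O(|g|+1)}$ members. By Lemma~\ref{standard} and Proposition~\ref{local}(b), each $E(g,e)$ involved is computable in exponential time. This completes the proof of Theorem~\ref{main}.\qed

\begin{corollary}\label{quadratic}
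A finitely generated group whose asymptotic cones are all simply connected has a boundedly asynchronous real-time combing. This applies to every group with a quadratic Dehn function, and so to a group which is not of type $FP_3$.
\end{corollary}
\begin{proof}
A group with simply connected cones has linear filling length \cite{Riley}, and a quadratic Dehn function implies that the cones are simply connected \cite{Papasoglu}. Stallings' group is not of type $FP_3$ \cite{Stallings} and has quadratic Dehn function \cite{DERY}.
\end{proof}

\section{Two properties of nilpotent groups}

Here we record, in the forms needed later, two facts of a familiar kind. In a Lie group, $|g|$ denotes distance from $1$ in a left invariant Riemannian metric. We use the estimate of Guivarc'h \cite{Guivarch}: in a simply connected nilpotent Lie group, $1+|g|$ is comparable to $1+\max_i\|Y_i\|^{1/i}$. Here $Y_i$ is the component of $\log g$ in the $i$-th \emph{layer}, a fixed complement to the $(i+1)$-st term of the lower central series in the $i$-th.

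\begin{lemma}\label{factor}
Let $N$ be a simply connected nilpotent Lie group whose Lie algebra is generated by a finite set $\Sigma$. Then there are $Z_1,\ldots,Z_q\in\Sigma$ and continuous functions $a_i:N\to\R$, with $a_i(1)=0$ and $|a_i(g)|=O(1+|g|)$, such that $g=\exp(a_1(g)Z_1)\cdots\exp(a_q(g)Z_q)$ for all $g$.
\end{lemma}
\begin{proof}
Use induction on the class $c$, and lift the formula for $N/\gamma_c(N)$. The remainder $z(g)\in\gamma_c(N)$ is continuous in $g$, with $z(1)=1$ and $|z(g)|=O(1+|g|)$. So it is a product of terms $\exp(bW)$, where $W$ runs through a basis consisting of $c$-fold brackets of elements of $\Sigma$, and $b=O((1+|g|)^c)$ is continuous and vanishes at $1$. Each such term is the corresponding $c$-fold commutator of elements $\exp(|b|^{1/c}Z)$, $Z\in\Sigma$, with the sign of $b$ inserted in the first exponent.
\end{proof}

Let $G$ be finitely generated and nilpotent-by-finite. Its balls of radius $r\ge1$ have size comparable to $r^e$ for some $e$ \cite{Bass,Guivarch}, and its asymptotic cones are simply connected \cite{Pansu}. Since $G$ is linear over $\Z$, its word problem is soluble in polynomial time, so its balls can be constructed in polynomial time. The next proof is the loop subdivision argument of \cite{Gromov,Papasoglu,Riley}, with attention to its running time.

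\begin{lemma}\label{loops}
For such a $G$ there is a constant $K$ such that every closed path at $1$ has a $K$-deformation to the constant walk, with ends fixed, which is computable in time polynomial in the length of the path.
\end{lemma}
\begin{proof}
We claim that there is an $M$ with the following property. For $n\ge M$, any closed $\lceil n/12\rceil$-walk at $1$ with $12$ steps can be reduced to a single term by at most $M$ insertions and deletions of terms, through closed $(n/6)$-walks at $1$. Otherwise, counterexamples for $M\to\infty$, scaled by $1/n$, define a closed $\frac1{12}$-walk in an asymptotic cone. The cone is geodesic and simply connected, so this walk can be reduced through $\frac17$-walks in finitely many moves. Representing the finitely many points used by sequences in $G$ gives a contradiction.

By polynomial growth, exhaustive search finds such a reduction in polynomial time. Let $w$ be a word of large length $n$ representing $1$. Cut it into $12$ nearly equal pieces, replace these by geodesics, and apply the claim. This transforms $w$ to the empty word by at most $M+12$ replacements of a subword $u$ by a word $v$ representing the same element, with $l(u)+l(v)\le n/2$. Carry out each one by expanding $u$ to $uv\inv v$ and erasing $uv\inv$ recursively. Words of bounded length are erased in one move.

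The recursion has bounded branching and depth at most $\log_2n$, so it takes polynomial time. All words occurring have length $O(n+n/2+\cdots)=O(n)$. The proof of Lemma~\ref{fl}(b) converts them to a deformation.
\end{proof}

\section{Polycyclic groups}

\begin{theorem}\label{polycyclic}
Every polycyclic-by-finite group has linear filling length, and has a bijective, boundedly asynchronous, real-time combing.
\end{theorem}

The length function is at most exponential. This cannot be improved in general. A combing with length function $f$ bounds the Dehn function by $O(nf(n))$ \cite{Bridson2}, and lattices in $Sol$ have exponential Dehn function \cite{ECHLPT}.

\begin{proof}
A polycyclic-by-finite group has a subgroup of finite index which is a cocompact lattice in a connected soluble Lie group \cite[Theorems 3.1 and 4.28]{Raghunathan}. Every connected Lie group is quasi-isometric to a closed connected group $S$ of real upper triangular matrices \cite[Lemma 6.7]{Cornulier}. By Theorem~\ref{main}, it suffices to prove (D) for such a group $S$.

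We first find continuous maps $Y_1,\ldots,Y_q$ from $S$ to its Lie algebra $\mathfrak s$ such that
\begin{equation}\label{exp}
g=\exp Y_1(g)\cdots\exp Y_q(g),\qquad Y_i(1)=0,\qquad\|Y_i(g)\|=O(1+|g|).
\end{equation}
This is a continuous version of the usual estimate for the exponential radical; compare \cite{Osin}.

Let $\mathfrak h$ be a Cartan subalgebra of $\mathfrak s$. The roots are real, so $\mathfrak s=\mathfrak h\oplus\bigoplus_{\alpha\ne0}\mathfrak s_\alpha$, where the $\mathfrak s_\alpha$ are generalised root spaces. They generate an ideal $\mathfrak e\subseteq[\mathfrak s,\mathfrak s]$. The group $E=\exp\mathfrak e$ is unipotent, and $S/E$ is simply connected and nilpotent. Apply Lemma~\ref{factor} to $S/E$ and lift the factors to $S$. This leaves a continuous remainder $e(g)\in E$, with $e(1)=1$, whose distance from $1$ in $S$ is $O(1+|g|)$. The matrix entries of $e(g)$, and hence those of $\log e(g)$, are therefore of size at most $2^{O(1+|g|)}$. So is its distance from $1$ in $E$.

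Now apply Lemma~\ref{factor} to $E$, with $\Sigma$ a union of bases of the $\mathfrak s_\alpha$. We obtain factors $\exp(aZ)$ with $Z\in\mathfrak s_\alpha$ and $|a|\le2^{O(1+|g|)}$. Choose $H\in\mathfrak h$ with $\alpha(H)=-2$, so that $\|e^{t\,{\rm ad}H}Z\|=O(e^{-t})$ for $t\ge0$. With $t=\log(1+|a|)$,
\[
\exp(aZ)=\exp(-tH)\,\exp(a\,e^{t\,{\rm ad}H}Z)\,\exp(tH).
\]
All three exponents are continuous in $g$, vanish at $1$ and are $O(1+|g|)$. This proves (\ref{exp}).

Let $f$ be a $K$-walk on $[0,n]$ from $1$ to $g$ in $S$, where $n\ge1$. For $1\le s\le n$ choose a shortest geodesic $b_s(\theta)$, $0\le\theta\le1$, from $1$ to $f(s-1)\inv f(s)$. Put $f_\theta(s)=b_1(\theta)\cdots b_s(\theta)$. Continue the $K$-walk $f_\theta$ to $g$ by applying (\ref{exp}) to $f_\theta(n)\inv g$ and dividing each of the $q$ factors into $n$ equal steps. These steps are bounded in terms of $K$, because $|f_\theta(n)\inv g|\le2Kn$. Now retain every $(q+1)$-st term.

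We obtain a continuous family of walks on $[0,n]$ from $1$ to $g$, with steps bounded in terms of $K$. Sampling $\theta$ finely gives a deformation. At $\theta=0$ the walk depends only on $g$ and $n$. At $\theta=1$ it is $s\mapsto f(\min((q+1)s,n))$, which is joined to $f$ by the walks $s\mapsto f(\min(s+h,(q+1)s,n))$, $0\le h\le n$. So all $K$-walks on $[0,n]$ from $1$ to $g$ deform to the same walk, and (D) follows.
\end{proof}

\section{Length functions for nilpotent groups}\label{poly}

The construction of Section~\ref{spiral} gives only an exponential bound on length. For nilpotent groups a different construction does better.

\begin{theorem}\label{nilpotent}
Every finitely generated nilpotent-by-finite group $G$ has a bijective, boundedly asynchronous, real-time combing with polynomially bounded length function.
\end{theorem}

Let $\PP(a,b)$ be the set of paths from $a$ to $b$, taken up to repetition of terms, and let $I=[0,1]$. We consider maps into $\PP(a,b)$ from cubes of bounded dimension, their boundaries, and products of these with $I$. Given a positive integer $r$, we call such a map $\phi$ \emph{controlled} if its values have length at most $(r+1)^{O(1)}$, and
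\[ \rho(\phi(u),\phi(v))=O(1)\quad\text{whenever}\quad\|u-v\|_\infty\le1/r. \]
Continuity is not required. In the next two lemmas, the constants in the conclusion depend only on $G$, $X$, the dimension and the constants in the hypothesis, and not on $r$, $a$ or $b$. Control is preserved by gluing along faces, and by composing with fixed Lipschitz maps of the connected domains. By a homotopy we mean a controlled map on a product with $I$.

\begin{lemma}\label{edge}
Any $\alpha,\beta\in\PP(a,b)$ of length $O(r)$ are the end values of a controlled map $I\to\PP(a,b)$.
\end{lemma}
\begin{proof}
Let $\omega=\alpha\beta\inv$ have length $n$, and let $F_0=\omega,F_1,\ldots$ be the deformation given by Lemma~\ref{loops}, translated to $a$. For $0\le s\le n$, let $\omega_s$ be the loop which follows $\omega$ to $\omega(s)$ and returns to $a$ through $F_0(s),F_1(s),\ldots$. These loops have polynomial length, $\omega_0$ is constant, $\omega_n=\omega$, and $\rho(\omega_s,\omega_{s+1})=O(1)$. So $O(r)$ steps of bounded Fr\'echet distance lead from $\beta$ to $\alpha\beta\inv\beta$. Retracting $\beta\inv\beta$ one edge at a time leads to $\alpha$ in $O(r)$ further steps.
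\end{proof}

\begin{lemma}\label{extend}
Let $j\ge2$, and let $\phi:\partial I^j\to\PP(a,b)$ be a controlled map whose value $\alpha$ at the origin has length $O(r)$. Then $\phi$ extends to a controlled map on $I^j$.
\end{lemma}
\begin{proof}
It suffices to find a homotopy from $\phi$ to the constant map $\alpha$, and place it on a collar of $\partial I^j$.

We first reduce to loops. Choose a facet $U$ of $I^j$ and a smaller concentric cube $C$ in $U$. The closure of $\partial I^j\setminus C$ is a disc, so the identity map of $\partial I^j$ is piecewise linearly homotopic to a map sending this disc to the origin. We may therefore assume that $\phi=\alpha$ on the disc.

Let $\chi:\partial I^j\to I$ be piecewise linear, equal to $1$ on $C$, and equal to $0$ off the interior of $U$. Let $\alpha_\kappa$ be the initial segment of $\alpha$ with $\lfloor\kappa\,l(\alpha)\rfloor$ edges. For $\theta\in I$, put $\psi_\theta(u)=\phi(u)\alpha\inv$ on $C$, and $\psi_\theta(u)=\alpha_\kappa\alpha_\kappa\inv$ with $\kappa=\max(\theta,\chi(u))$ elsewhere. Then $\phi$ is homotopic to $\phi\alpha\inv\alpha=\psi_1\alpha$, and so to $\psi_0\alpha$. The loops $\psi=\psi_0$ are trivial off the interior of $U$. It remains to contract $\psi$ on $U$, keeping it trivial on $\partial U$.

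Rescale the last coordinate, so that $U=I^{j-2}\times[-r,r]$. For $v\in I^{j-2}$ and integers $0\le i\le r$, form the concatenations
\begin{align*}
A_i(v)&=\psi(v,-r)\,\psi(v,-r+1)\cdots\psi(v,-i),\\
B_i(v)&=\psi(v,i)\,\psi(v,i+1)\cdots\psi(v,r).
\end{align*}
For $(x,y)\in[-r,r]^2$, let $i=\lceil\max(|x|,|y|)\rceil$, and define
\[
\Psi(v,x,y)=\begin{cases}A_i(v)\,\psi(v,x)\,B_i(v)&\text{if }y\le-|x|,\\
A_i(v)\,B_i(v)&\text{otherwise.}\end{cases}
\]
This equals $\psi(v,x)$ when $y=-r$. It is trivial when $y=r$, when $x=\pm r$, and when $v\in\partial I^{j-2}$. It has at most $2r+3$ factors, so its length is polynomially bounded.

By (\ref{max}), changing $v$ by at most $1/r$, or changing $x$ by $O(1)$ in the middle factor, moves $\Psi$ a bounded distance. The first factor of $A_i$ is trivial. Discard it, and match each remaining factor $\psi(v,s)$ with the factor $\psi(v,s-1)$ of $A_{i+1}$. This gives $\rho(A_i,A_{i+1})=O(1)$, and similarly for $B_i$. Finally, within bounded distance of the dividing line $y=-|x|$, the number $x$ is within $O(1)$ of $-i$ or of $i$. The same shift of factors then bounds $\rho(A_i\psi(v,x),A_i)$ or $\rho(\psi(v,x)B_i,B_i)$ respectively. So $\Psi$ is the required homotopy.
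\end{proof}

\begin{proof}[Proof of Theorem~\ref{nilpotent}]
For $k\ge0$, let $V_k$ be the maximal $2^k$-separated subset of $\{v:|v|\ge4\cdot2^k\}$ chosen greedily in ShortLex order. A \emph{marker} of \emph{level} $k$ and \emph{position} $v$ is a pair $(k,v)$ with $v\in V_k\cup\{1\}$. Its \emph{core} $C$ is the ball about $v$ of radius $2^k$ if $v\ne1$, and of radius $4\cdot2^k$ if $v=1$. Its \emph{weight} at $g$ is $\max\{0,1-2^{-k}d(g,C)\}$.

At each level some marker has weight $1$ at $g$. Those of positive weight satisfy $d(g,v)<5\cdot2^k$, so by the growth estimate there are at most $N$ of them, for a constant $N$. If $2^k\ge|g|$, only $(k,1)$ has positive weight. At level $0$ all weights are $0$ or $1$.

Order the markers by decreasing level, and then by position. A \emph{chain} is an increasing sequence $\mu=(\mu_0,\ldots,\mu_{j+1})$ of markers, with $0\le j\le4N$, whose levels lie within $1$ of one another, and whose positions $v_i$ lie within $20r$ of one another. Here $r=2^k$, where $k$ is the least level in $\mu$. Subsequences with at least two terms are again chains, with scale $r$ or $2r$.

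By induction on $j$ we define controlled maps $\Theta_\mu:I^j\to\PP(v_0,v_{j+1})$. For $j=0$ the value is $[v_0,v_1]$. For $j>0$ we require that
\begin{equation}\label{faces}
\Theta_\mu=\begin{cases}
\Theta_{(\mu_0,\ldots,\mu_{i-1},\mu_{i+1},\ldots,\mu_{j+1})}&\text{on the face }u_i=0,\\
\Theta_{(\mu_0,\ldots,\mu_i)}\,\Theta_{(\mu_i,\ldots,\mu_{j+1})}&\text{on the face }u_i=1,
\end{cases}
\end{equation}
where the coordinate $u_h$ always belongs to $\mu_h$. By the same rules for shorter chains, these prescriptions agree where faces meet, and the value at the origin is a geodesic. So Lemma~\ref{edge}, when $j=1$, or Lemma~\ref{extend}, when $j\ge2$, provides $\Theta_\mu$. Since $j\le4N$, the constants are uniform over all chains.

Given $g$, choose $k_0$ with $2^{k_0}>|g|$. List in order the markers of level at most $k_0$ with positive weight at $g$. The list starts with $(k_0,1)$ and ends with a marker of level $0$, and both have weight $1$. The markers of weight $1$ cut it into chains. Evaluate each corresponding $\Theta_\mu$ at the weights of the interior markers of $\mu$, and concatenate. If $w$ denotes the system of weights at $g$, call the resulting path $\Gamma(w)$. It does not depend on $k_0$, starts at $1$, and ends within distance $4$ of $g$. Append a geodesic to $g$ to obtain $\gamma_g$.

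Let $g'$ be adjacent to $g$, with weights $w'$. Put $w''=\max(w,w')$, and form $\Gamma(w'')$ in the same way. Consider two successive markers with $w=1$. Together with the markers between them with $w''>0$, they form a chain $\mu$. By (\ref{faces}), the corresponding parts of $\Gamma(w)$ and $\Gamma(w'')$ are $\Theta_\mu(w)$ and $\Theta_\mu(w'')$. These are a bounded Fr\'echet distance apart, because $|w-w''|\le1/r$ on $\mu$. The rest of $\Gamma(w'')$ joins at most $2N$ markers of level $0$ near $g$ by geodesics, so has bounded length. By (\ref{max}), $\rho(\Gamma(w),\Gamma(w''))=O(1)$. The same holds for $w'$, so $\{\gamma_g\}$ is a combing.

It remains to consider computation. With $k_0$ minimal, the markers needed for $g$ are found in a ball of radius $O(|g|+1)$, and form $O(\log(|g|+2))$ chains. The maps of Lemma~\ref{edge} are computable in polynomial time by Lemma~\ref{loops}. In Lemma~\ref{extend} the auxiliary maps of cubes can be fixed once for each dimension, and given piecewise by rational formulas. A value of the extension at a rational point then requires $O(r)$ values of the boundary map. The recursion has depth at most $4N$, so $\gamma_g$ is computable in polynomial time. Proposition~\ref{padding} completes the proof.
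\end{proof}

The degree obtained depends on $N$, and not just on the class. When there are dilations, the combing of Gromov and Pittet \cite{Gromov,Pittet} can be made real-time without increasing its degree.

\begin{proposition}\label{graded}
Let $G$ be a finitely generated torsion-free nilpotent group of class $c\ge2$ whose rational Lie algebra is graded by the positive integers. Then $G$ has a boundedly asynchronous real-time combing with length function $O(n^c)$.
\end{proposition}
\begin{proof}
We work in the real Mal'cev completion, with rational layers. Let $\delta_t$, $0\le t\le1$, be the endomorphism which acts as $t^i$ in degree $i$ of the grading. For $g\in G$, let $B$ be the least power of $2$ such that, for each $i$, the coordinates of $\log g$ in the $i$-th layer are at most $B^{2i}$ in absolute value. Then $M=B^2$ is comparable to $|g|+1$. Put $\sigma_g(s)=\delta_{s/M^c}(g)$ for $0\le s\le M^c$. Since $d(\delta_t(g),\delta_t(gx))=|\delta_t(x)|$ is bounded, the curves for adjacent elements fellow-travel under a linear change of time, with slope bounded above and below.

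Write $g=x_1\cdots x_n$ geodesically. The left logarithmic derivative of $t\mapsto\delta_t(g)$ is a sum of $n$ bounded vectors, the $i$-th transformed by ${\rm Ad}\,\delta_t(x_{i+1}\cdots x_n)\inv$. So its component in the $j$-th layer is $O(M^j)$. It is a polynomial in $t$ of bounded degree, so its derivative satisfies the same bounds. Hence on an interval of length $M$ the velocity of $\sigma_g$ is $\zeta+O(1/M)$, for a constant bounded vector $\zeta$ in the last layer. As $\zeta$ is central, on that interval $\sigma_g$ stays boundedly close to a translate of the line $\exp(s\zeta)$.

Divide $[0,M^c]$ into intervals of length $M$, and each interval into $B$ pieces of length $B$. For each interval compute one word $\pi$ which follows $\exp(s\zeta)$, $0\le s\le B$, using boundedly many letters and one extra symbol $*$ per unit of time. For each piece write $\pi$, followed by a word of bounded length leading to the element of $G$ obtained by rounding the end of that piece of $\sigma_g$. All the arithmetic involves numbers with $O(\log(M+1))$ digits. So the word for an interval is produced in $O(M)$ moves: $\pi$ costs $B(\log(M+1))^{O(1)}$, and each copy with its correction costs $O(B)$.

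Replace each $*$ by $(aa\inv)^C$, for a large constant $C$. A real-time machine can then prepare the word for the next interval on one tape while it compares the current word, on another, with the input. Precede the whole by a binary code for the coordinates of $g$, written in trivial loops as in Proposition~\ref{padding}, and by one copy of $aa\inv$ for each move used in preparing the first interval. This prefix has length comparable to $M$, and each unit of $s$ occupies a positive bounded number of letters. So the combing is boundedly asynchronous, and the word for $g$ has length $O(M^c)$.
\end{proof}

\begin{corollary}
Every finitely generated nilpotent group of class $2$ has a boundedly asynchronous real-time combing whose length function is at most quadratic.
\end{corollary}
\begin{proof}
By \cite[Proposition 4.1]{GHR}, such a combing passes from a subgroup of finite index to the whole group, so we may assume that the group is torsion-free. Free abelian groups have geodesic synchronous real-time combings \cite[Theorem 3.1]{GHR}. A Lie algebra of class $2$ is graded by its two layers, so otherwise Proposition~\ref{graded} applies.
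\end{proof}

\end{document}
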